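\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{obs}[Theorem]{Observation}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}

\title{On the Localization of Light among Random Conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Anderson localization at low frequencies for Maxwell's equations in three dimensions,
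outside a percolating Poisson cloud of perfectly conducting balls with random radii.
We obtain the same for the Dirichlet Laplacian outside a Poisson cloud of identical star-shaped obstacles,
in all dimensions and at all intensities.
\end{abstract}

\section{Introduction}

Anderson~\cite{An58} predicted that disorder can bring the propagation of waves to a halt.
John~\cite{Jo84} and Anderson~\cite{An85} raised the question whether this happens to light in three dimensions.
In spectral terms, one asks for random media whose Maxwell operator has dense pure point spectrum
with exponentially decaying eigenfields.
Figotin and Klein~\cite{FK97} obtained such media as random perturbations of periodic dielectrics
with a spectral gap; see also~\cite{KK04}.
For media without an underlying crystal, the matter has been in doubt even among physicists~\cite{SP16}.
In 2023, Yamilov et al.~\cite{Ya23} found numerical evidence of localization in the space between overlapping,
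randomly placed, perfectly conducting balls.
In this paper, we prove localization for such media,
provided that the radii of the balls have some spread, which may be arbitrarily small.

Let $\omega$ be a Poisson process of intensity $\rho$ in $\R^3$.
About its points, place closed balls with independent radii.
We assume that the radii have a common density $g$ of bounded variation with support in an interval $[1,r_0]$;
the uniform distribution on $[1,1+\ve]$ is an example.
Let $O$ be the union of the balls and $D=\R^3\setminus O$.
Denote by $\dd$ the operator $\curl$ in $L^2(D,\mathbb C^3)$,
defined on those fields whose extension by zero has square-integrable curl on $\R^3$.
This is the boundary condition of a perfect conductor.
The operator $\dd$ is closed and densely defined, so that
\begin{align}\label{T}
 T=\begin{pmatrix}0&\dd^*\\ \dd&0\end{pmatrix}
\end{align}
is self-adjoint.
Maxwell's equations in $D$ read ${\rm i}\partial_t\Psi=T\Psi$, where $\Psi=(E,{\rm i}H)$.

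For a lattice point $x\in\Z^m$, let $1_x$ be the characteristic function of $x+(-1,1)^m$.
Say that a random self-adjoint operator $S$ over a subset of $\R^m$ is \emph{localized} in a compact interval $I$,
with spectral projection $P_I$, if
\begin{enumerate}\itemsep=0pt
\item[(1)] almost surely, the spectrum of $S$ in $I$ is pure point;
\item[(2)] there is a $\mu>0$ such that, almost surely, each eigenvector $\Psi$ with eigenvalue in $I$
satisfies $\|1_x\Psi\|\le C_\Psi{\rm e}^{-\mu|x|}$ for all $x$;
\item[(3)] $\EE\sup_{t\in\R}\|1_x{\rm e}^{-{\rm i}tS}P_I1_y\|\le C_p(1+|x-y|)^{-p}$ for all $p>0$ and all $x$, $y$.
\end{enumerate}
Let $\rho_c$ be the critical intensity for the percolation of unit balls in $\R^3$.

\begin{Theorem}\label{thmM}
If $\rho>\rho_c$, then the spectrum of the Maxwell operator $T$ is almost surely equal to $\R$,
and there is a $k_*>0$ such that $T$ is localized in each compact subinterval of $(0,k_*]$.
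\end{Theorem}

Since $T$ and $-T$ are conjugate, the spectrum of $T$ is then pure point in $[-k_*,k_*]$.

The point of Theorem~\ref{thmM} is that it does not require $D$ to fall apart into bounded cavities.
By Sarkar~\cite{Sa97}, the complement of the unit balls percolates up to an intensity $\rho_c^*>\rho_c$.
Numerically, $\rho_c$ and $\rho_c^*$ correspond to covered volume fractions of about $0.29$ and $0.97$.
By scaling and monotonicity, $D$ has an unbounded component if $\rho r_0^3<\rho_c^*$.
In that case, the frequencies of the eigenfields which do not vanish on the unbounded part of $D$
are dense in $[0,k_*]$; see Observation~\ref{spec}.
We do not know of an earlier proof of localization for Maxwell's equations in a percolating three-dimensional
medium without periodic background.

The scalar counterpart of our medium is the quantum Lorentz gas with hard scatterers,
or Kac--Luttinger model~\cite{KL74}.
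Here we need no randomness beyond the positions of the obstacles.
Say that a compact set $K\subseteq\R^m$ is \emph{admissible} if it has positive volume and if there is a non-zero
symmetric matrix $A\ge0$ such that ${\rm e}^{-tA}K\subseteq K$ for all $t\ge0$.
Bodies which are star-shaped about the origin are admissible.
So is a round solid torus, with $A$ the projection onto its axis.

\begin{Theorem}\label{thmS}
Let $K\subseteq\R^m$ be admissible and $\omega$ be a Poisson process in $\R^m$ of any intensity $\rho>0$.
Then the spectrum of the Dirichlet Laplacian $\Delta$ of $D=\R^m\setminus(\omega+K)$ is almost surely $[0,\infty)$,
and there is a $\lambda_*>0$ such that $\Delta$ is localized in each compact subinterval of $(0,\lambda_*]$.
\end{Theorem}

For bounded potential bumps in place of hard obstacles, localization is due to Germinet, Hislop, and Klein~\cite{GHK07}.
They build on Bourgain--Kenig~\cite{BK05} and hence on quantitative unique continuation,
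which is not available across hard obstacles.

Our starting point is the method by which Ballmann, Mukherjee, and Polymerakis~\cite{BMP23},
following Rellich~\cite{Re43}, Xavier~\cite{Xa88}, and Donnelly--Garofalo~\cite{DG92},
prove absolute continuity of spectra of Hadamard manifolds.
They insert into Rellich's identity the gradient of a function with constant Laplacian which is convex,
though not strictly so.
We let the flow of such a gradient act on the random medium.
Convexity makes the eigenvalues move monotonically.
Constancy of the Laplacian makes the flow carry Poisson processes to Poisson processes of nearly the same intensity.
What is absolutely continuous is then the distribution of the eigenvalues in a box,
and we arrive at an estimate of Wegner type~\cite{We81}.
The closest precedent for this step is the work of Sznitman~\cite{Sz23},
who dilates a Poisson cloud of hard balls to show that its lowest Dirichlet eigenvalue does not concentrate.

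The second ingredient is a Poincar\'e inequality for $\curl$ outside a percolating conductor.
It is a random version of the low frequency cutoff of wire meshes~\cite{PHSY96}.
The two ingredients enter a multiscale induction, which goes back to~\cite{FS83,DK89}.
We carry it out in full, since the number of eigenvalues in a box has no deterministic bound in our situation.
Our arguments leave open Maxwell's equations for balls of exactly equal radii;
the reason is explained in Section~\ref{secweg}.

\section{Preliminaries}

We refer to the settings of Theorems~\ref{thmM} and~\ref{thmS} as cases (M) and (S).
In case (M), we let $m=3$ and $A$ be the identity,
and we discard the null event that two of the balls are tangent.
In case (S), we let $\dd$ be the gradient on $H^1_0(D)$, define $T$ by~\eqref{T},
and choose $r_0$ with $K\subseteq B(0,r_0)$.
After rotating $\R^m$ and rescaling $A$,
we may assume that $A$ is diagonal with entries in $[0,1]$, the first one being $1$.
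In both cases, $b(x)=\langle Ax,x\rangle/2$ is convex, $X=\nabla b$ has constant divergence $h=\tr A$,
and the flow of $X$ is $F_t={\rm e}^{tA}$.

We call the points of $\omega$ \emph{centers} and write $Q_L(x)=x+(-L,L)^m$ and $Q_L=Q_L(0)$.
The lengths $L$ and $\ell$ are always sufficiently large integers.
Diameters refer to the maximum norm $|\cdot|_\infty$.
Positive constants $c$, $C$ depend only on the model and may change from line to line.
Norms without index are $L^2$-norms or operator norms, $\|\cdot\|_Q$ is the $L^2$-norm over $Q$,
and fields on $D$ are extended by zero.

A bounded real Lipschitz function $\chi$ preserves the domain of $\dd$ and, by duality, that of $\dd^*$.
The commutator $[T,\chi]$ is the multiplication by a matrix function, and
\begin{align}\label{comm}
 |[T,\chi]\Psi|\le|\nabla\chi|\,|\Psi|\qquad\text{pointwise}.
\end{align}

For an open box $\Lambda$, let $2\Lambda$ be the concentric box of twice the size.
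Remove from $2\Lambda$ only the obstacles with centers in $\Lambda$, and define an operator as in~\eqref{T},
with periodic conditions on $\partial(2\Lambda)$ in case (M) and the Dirichlet condition in case (S).
We use boxes of random size.
Let $s_{L,x}$, where $L\in\mathbb N$ and $x\in\Z^m$, be uniformly distributed on $[0,1]$,
independently of each other and of the medium.
Let $T_L(x)$ be the operator associated to
\begin{align*}
 \Lambda=x+F_sQ_{2L},\qquad s=s_{L,x}.
\end{align*}
Then $Q_{2L}(x)\subseteq\Lambda\subseteq Q_{6L}(x)$.
In particular, $T$ and $T_L(x)$ have the same obstacles near the closure of $Q_L(x)$.
Hence, if $\Psi\in\dom T$ vanishes outside $Q_L(x)$, then
\begin{align}\label{local}
 \Psi\in\dom T_L(x)\qquad\text{and}\qquad T_L(x)\Psi=T\Psi.
\end{align}
Denote by $N_L(x)$ the rank of the spectral projection of $T_L(x)$ associated to $(0,1]$.
It equals the corresponding rank for the operator $\dd^*\dd$ of the box.
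Finally, set $\sigma_L(x)=\sigma(T_L(x))\cap[1/L,1]$.

\begin{obs}\label{spec}
Almost surely, $\sigma(T)=\R$.
If $D$ has unbounded components with positive probability,
then, almost surely, each real number has a Weyl sequence supported in their union.
\end{obs}

\begin{proof}
By~\eqref{comm}, plane waves which are cut off in larger and larger cubes in $D$ form Weyl sequences.
Such cubes exist by ergodicity.
In the second situation, the origin lies in an unbounded component with positive probability.
This remains true upon deleting the centers in $Q_L$, which are independent of the other ones.
Thus, with positive probability, $Q_{L-r_0}$ lies in an unbounded component, and ergodicity applies again.
\end{proof}

\section{Fields outside unions of balls}

The kernel of $\curl$ contains the gradients of all $H^1$ functions which are constant on each ball.
To estimate a field modulo this kernel, we have to extend functions from $O$ to $\R^3$.
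It is essential that narrow gaps between balls cost only a logarithm.

Consider finitely many balls $B_i$ with radii in $[1,r_0]$ and distinct centers $x_i$.
Let $n_*$ be the largest number of centers in a unit cell of $\Z^3$.
Let $\delta$ be the minimum of $1$, the distances between distinct centers, and the distances between disjoint balls.
For the balls with centers in $Q_L$, the Poisson tail bound and the expected number of offending pairs give
\begin{align}\label{generic}
 \PP(n_*>n)\le CL^3{\rm e}^{-n}\qquad\text{and}\qquad\PP(\delta<t)\le CL^3t.
\end{align}
Set $\Gamma_4=\delta^{-1/2}$ and $\Gamma_6=\log(2/\delta)$.
For $p>3$, functions in $W^{1,p}$ are identified with their continuous representatives.

\begin{Lemma}\label{ext}
Let $p\in\{4,6\}$, and let $f_i\in W^{1,p}(B_i)$ satisfy $f_i=f_j$ on $B_i\cap B_j$.
Then there is an $f\in H^1(\R^3)$ with $f=f_i$ on $B_i$, for all $i$, such that
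\begin{align*}
 \|\nabla f\|^2\le Cn_*\Gamma_p\sum\nolimits_i\|f_i\|_{W^{1,p}(B_i)}^2.
\end{align*}
Moreover, $f$ is supported within distance $1$ of the balls with $f_i\ne0$.
\end{Lemma}

\begin{proof}
We may assume that the $f_i$ are real.
Let $t_i$ be the distance function to $B_i$.
Extend $f_i$ to $\R^3$, with support in $\{t_i\le1\}$ and with comparable $W^{1,p}$-norm.
This norm controls the $C^\alpha$-norm, where $\alpha=1-3/p$.

We first treat two balls $B_i$, $B_j$. Put $w=f_i-f_j$, $t=t_i+t_j$, $a=|x_i-x_j|$,
and $U_{ij}=\{t_i>0,\ t_j>0,\ t\le1\}$.
We claim that
\begin{align}\label{pair}
 \int_{U_{ij}}w^2t^{-2}\le C\Gamma_p\|w\|_{C^\alpha}^2.
\end{align}
Normalize $\|w\|_{C^\alpha}=1$.
In terms of the distances $s_i$, $s_j$ to the centers and the angle $\vartheta$ about the line through them,
the volume element is $a^{-1}s_is_j\,\dd s_i\,\dd s_j\,\dd\vartheta$.
Hence the part of $U_{ij}$ where $s/2<t\le s$ has volume at most $C\min(s,s^2/a)$.
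We sum over $s=1,\frac12,\frac14,\dots$ and distinguish three cases.

If the balls are disjoint, then $a\ge2$ and $t\ge\delta$.
There are at most $C\log(2/\delta)$ non-zero terms, and each of them is bounded by $C$.

Suppose that the balls meet and that $a\ge1$.
For $y\in U_{ij}$, let $z$ be the closest point of $B_i\cap B_j$.
The midpoint $y'$ of $y$ and $z$ lies outside one of the two balls, say outside $B_i$, of radius $r_i$. Then
\begin{align*}
 r_i^2<|y'-x_i|^2=\tfrac12|y-x_i|^2+\tfrac12|z-x_i|^2-\tfrac14|y-z|^2\le r_i^2+Ct(y)-\tfrac14|y-z|^2.
\end{align*}
Since $w(z)=0$, we get $w^2\le Ct^\alpha$, and the sum is at most $C\sum s^\alpha\le C$.

If $a<1$, then both balls contain the ball of radius $1/2$ about the midpoint $o$ of their centers.
For $y\in U_{ij}$ and $t=t(y)$, convexity shows that $(y+2to)/(1+2t)$ lies in both balls.
Hence $w^2\le Ct^{2\alpha}$, and the sum is at most
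$C\sum_{s\ge a}s^{2\alpha-1}+Ca^{-1}\sum_{s<a}s^{2\alpha}\le C\Gamma_p$, since $a\ge\delta$.
This proves~\eqref{pair}.

The function $\theta=t_j/t$ is locally Lipschitz outside $B_i\cap B_j$, with $|\nabla\theta|\le1/t$.
It equals $1$ on $B_i\setminus B_j$ and $0$ on $B_j\setminus B_i$.
Therefore $f_{ij}=f_j+\theta w$, where $\theta w=0$ on $B_i\cap B_j$, equals $f_i$ on $B_i$ and $f_j$ on $B_j$.
Approximate $w$ by $\operatorname{sign}(w)(|w|-\ve)_+$, which vanishes near $B_i\cap B_j$.
By~\eqref{pair} and dominated convergence, $f_{ij}\in H^1(\R^3)$ and
\begin{align}\label{gradpair}
 |\nabla f_{ij}|\le|\nabla f_i|+|\nabla f_j|+|f_i|+|f_j|+1_{U_{ij}}|w|/t.
\end{align}

Put $f_{ii}=f_i$ and, as in the proof of the Stone--Weierstrass theorem, $f=\max_i\min_jf_{ij}$.
On $B_k$, we have $\min_jf_{ij}\le f_{ik}=f_k$, with equality for $i=k$. Thus $f=f_k$ there.
Since $|f|\le\max_i|f_i|$, the support of $f$ is as asserted.
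Almost everywhere, $|\nabla f|\le\max_{i,j}|\nabla f_{ij}|$.
For given $i$, at most $Cn_*$ of the $U_{ij}$ are non-empty.
Now the estimate follows from~\eqref{pair} and~\eqref{gradpair}.
\end{proof}

\begin{Proposition}\label{count}
In both cases, $\EE\,N_L(x)^{1/12}\le CL^{2m}$.
\end{Proposition}

\begin{proof}
In case (S), domain monotonicity gives $N_L(x)\le CL^m$.
In case (M), we work on the torus $2\Lambda$, which contains $n$ balls, say.
Let $E$ belong to the spectral subspace of $\dd^*\dd$ associated to $(0,1]$.
Then $E\perp\ker\dd$ and $\|\curl E\|\le\|E\|$.
Let $R\ge1$, and suppose that the Fourier coefficients of $E$ vanish at all frequencies of length at most $R$.
These are at most $C(LR)^3$ linear conditions.
In the Hodge decomposition $E=V+\nabla\vf$, with $\diver V=0$ and $\vf$ of mean zero,
we then have $\|\nabla V\|\le\|E\|$ and $\|V\|\le\|E\|/R$.
By the H\"older and Sobolev inequalities,
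\begin{align*}
 \|V\|_{L^4}\le\|V\|^{1/4}\|V\|_{L^6}^{3/4}\le CR^{-1/4}\|E\|.
\end{align*}
Impose the $n$ further conditions that $\vf$ has mean zero on each ball.
Since $\nabla\vf=-V$ on the balls, we get $\|\vf\|_{W^{1,4}(B_i)}\le CR^{-1/4}\|E\|$.
Let $f$ be the extension of the $\vf|_{B_i}$ from Lemma~\ref{ext}.
Then $\nabla(\vf-f)\in\ker\dd$, and hence
\begin{align*}
 \|E\|\le\|E-\nabla(\vf-f)\|=\|V+\nabla f\|\le\bigl(R^{-1}+Cn(\delta R)^{-1/4}\bigr)\|E\|.
\end{align*}
If $R$ is a large multiple of $(1+n)^4/\delta$, this forces $E=0$.
Therefore $N_L(x)\le CL^3(1+n)^{12}\delta^{-3}$.
Now $\EE(1+n)^2\le CL^6$ and, by~\eqref{generic}, $\EE\,\delta^{-1/2}\le CL^3$.
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

A \emph{chain} is a sequence of balls in which consecutive ones meet,
and a \emph{cluster} is a maximal family of balls connected by chains.
Given $\ell$, call a ball \emph{grounded} if the set of centers of its cluster has diameter greater than $2\ell$.
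The assumption $\rho>\rho_c$ is used only for the following fact, which we prove in Appendix~\ref{secperc}.

\begin{Lemma}\label{perc}
In case {\rm(M)}, with probability at least $1-\exp(-\ell^{1/7})$, some grounded ball has its center in $Q_{2\ell}$,
and any two grounded balls with centers in $Q_{5\ell}$ are joined by a chain with centers in $Q_{6\ell}$.
\end{Lemma}

\begin{Proposition}\label{poinc}
In both cases, there is an event $G_L(x)$ of probability at least $1-\exp(-L^c)$,
depending only on the obstacles with centers in $Q_{6L}(x)$, on which
\begin{align*}
 \dist(u,\ker\dd)\le L^{1/5}\|\dd u\|
\end{align*}
for all $u\in\dom\dd$ which vanish outside $Q_L(x)$.
\end{Proposition}

\begin{proof}
Let $x=0$.
In case (S), cover $Q_L$ by cubes $Q$ from a grid of mesh $\ell=\lfloor L^{1/(5m+5)}\rfloor$,
and let $G_L$ be the event that each of them contains a whole obstacle.
Then $u$ vanishes on a subset of $Q$ of volume $|K|$.
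Hence its mean $\bar u$ over $Q$ satisfies $|\bar u||K|^{1/2}\le\|u-\bar u\|_Q\le\ell\|\nabla u\|_Q$.
Thus $\|u\|_Q\le C\ell^{1+m/2}\|\nabla u\|_Q$, which suffices.

In case (M), let $\ell=\lfloor L^{1/60}\rfloor$.
Let $G_L$ be the event that the balls with centers in $Q_{3L}$ satisfy $n_*\le\ell$ and $\delta\ge{\rm e}^{-\ell}$
and that the conclusion of Lemma~\ref{perc} holds about each $z\in\ell\Z^3\cap Q_{2L}$.
By~\eqref{generic} and Lemma~\ref{perc}, its probability is as asserted.

For $z\in\ell\Z^3$, set $b_z=\|\curl u\|_{Q_{7\ell}(z)}$.
On a cube, $\curl$ has a bounded right inverse from divergence free $L^2$ fields to $H^1$ fields~\cite{CM10}.
Since $H^1\subseteq L^6$, we can write
\begin{align*}
 u=V_z+\nabla\vf_z\quad\text{on }Q_{7\ell}(z),\qquad\vf_z\in H^1,\qquad\|V_z\|_{L^6}\le Cb_z.
\end{align*}
The last inequality is scale invariant, so that $C$ does not depend on $\ell$.
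On each ball in $Q_{7\ell}(z)$, we have $\nabla\vf_z=-V_z$.
By Morrey's inequality, the oscillation of $\vf_z$ on such a ball is at most $Cb_z$.
For $z\in Q_{2L}$, there are at most $C\ell^4$ such balls.
Normalize $\vf_z$ to vanish at the center of one grounded ball in $Q_{2\ell}(z)$. Following chains, we get
\begin{align}\label{ground}
 |\vf_z|\le C\ell^4b_z\qquad\text{on all grounded balls with centers in }Q_{5\ell}(z).
\end{align}
For $z\notin Q_{2L}$, take $\vf_z=0$.
Then $\vf_z=0$ whenever $Q_{7\ell}(z)$ misses $Q_L$.

If $|z-z'|_\infty\le\ell$, then $\vf_{z'}-\vf_z$ has gradient $V_z-V_{z'}$ on $Q_{2\ell}(z)$,
and~\eqref{ground} bounds its value at one point of that cube.
By Morrey's inequality again, $|\vf_{z'}-\vf_z|\le C\ell^4(b_z+b_{z'})$ on $Q_{2\ell}(z)$.
Choose a partition of unity $(\zeta_z)$ such that $\zeta_z$ vanishes outside $Q_\ell(z)$ and $|\nabla\zeta_z|\le C/\ell$.
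Set $\vf=\sum\zeta_z\vf_z$ and $V=u-\nabla\vf$. On $Q_\ell(z)$, we have
\begin{align*}
 V=\sum\nolimits_{z'}\zeta_{z'}V_{z'}-\sum\nolimits_{z'}(\vf_{z'}-\vf_z)\nabla\zeta_{z'}.
\end{align*}
Let $\beta_z$ be the sum of the $b_{z'}$ with $|z'-z|_\infty\le5\ell$. We conclude that
\begin{align}\label{V}
 \|V\|_{L^6(Q_{4\ell}(z))}\le C\ell^4\beta_z,\qquad\text{where}\quad\sum\beta_z^2\le C\|\curl u\|^2.
\end{align}
In particular, $\|V\|\le C\ell^5\|\curl u\|$.

On a grounded ball $B_i$, let $f_i=\vf$.
In each of the other clusters, choose one center $y$, and let $f_i=\vf-\vf(y)$ on the balls $B_i$ of that cluster.
Then $f_i=f_j$ on $B_i\cap B_j$, $\nabla f_i=-V$, and $f_i=0$ unless $x_i\in Q_{L+12\ell}$.
We claim that
\begin{align*}
 \|f_i\|_{W^{1,6}(B_i)}\le C\ell^8\beta_z\qquad\text{if }x_i\in Q_\ell(z).
\end{align*}
For grounded balls, this follows from~\eqref{ground} and~\eqref{V}.
Otherwise, the cluster of $B_i$ consists of at most $C\ell^4$ balls in $Q_{4\ell}(z)$,
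and~\eqref{V} bounds the oscillation of $\vf$ on each of them.

Lemma~\ref{ext}, applied to the balls with centers in $Q_{2L}$, now yields an extension $f$ with
\begin{align*}
 \|\nabla f\|^2\le C\ell^2\cdot\ell^4\cdot\ell^{16}\|\curl u\|^2.
\end{align*}
Both $\vf$ and $f$ vanish on all remaining balls.
Thus $\vf-f$ is constant on every ball, and $\nabla(\vf-f)\in\ker\dd$.
Hence $\dist(u,\ker\dd)\le\|V+\nabla f\|\le C\ell^{11}\|\curl u\|\le L^{1/5}\|\curl u\|$.
\end{proof}

\section{Absolutely continuous eigenvalue distribution}\label{secweg}

Let $u$ be a normalized Dirichlet eigenfunction of a smooth bounded domain $\Omega$ with outer normal $\nu$.
Since $\diver X$ is constant, Rellich's identity, see~\cite[Section~3]{BMP23}, integrates to
\begin{align}\label{rellich}
 2\int_\Omega\langle\nabla_{\nabla u}X,\nabla u\rangle=\int_{\partial\Omega}|\nabla u|^2\langle X,\nu\rangle.
\end{align}
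The left-hand side is non-negative, by the convexity of $b$.
The right-hand side is the rate at which the eigenvalue decreases if $\partial\Omega$ moves with $X$.
If admissible obstacles move rigidly with their centers instead, the eigenvalue decreases at least as fast.
For Maxwell's equations, the density $|\nabla u|^2$ on the boundary is replaced by $|H|^2-|E|^2$, which has no sign.
For that reason, we let the radii take part in the motion.
We now derive a finite version of~\eqref{rellich}, which needs no regularity of the boundary.

The operator $T_L(0)$ is determined by the \emph{configuration} $\xi$,
consisting of $s=s_{L,0}$ and the obstacles with centers in $F_sQ_{2L}$.
For $-1\le t\le0$, define $\xi_t$ by replacing $s$ with $s+t$ and each center $y$ with $F_ty$.
In case (M), multiply the radii by ${\rm e}^t$.
In case (S), the obstacles remain translates of $K$.
Let $T(\xi_t)$ be the associated operator.

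\begin{Lemma}\label{speed}
Almost surely, there are functions $k_j$ on $[-1,0]$, $1\le j\le N_L(0)$,
such that the spectrum of $T(\xi_t)$ in $(0,1]$ consists of some of the $k_j(t)$ and such that
\begin{align*}
 |k_j(t)-k_j(t')|\ge cL^{-2}|t-t'|\qquad\text{whenever}\quad k_j(t),k_j(t')\in[1/L,1].
\end{align*}
\end{Lemma}

\begin{proof}
In case (M), $F_t$ is a homothety between the two perforated tori.
Hence we can take $k_j(t)={\rm e}^{-t}k_j$, where the $k_j$ are the eigenvalues of $T(\xi)$ in $(0,1]$.

In case (S), let $k_j(t)^2$ be the $j$-th Dirichlet eigenvalue of the domain $\Omega_t$ of $\xi_t$, with $k_j(t)>0$.
Let $\tau=t'-t\in(0,1]$.
Since $F_\tau(y+K)\supseteq F_\tau y+K$, we have $F_\tau\Omega_t\subseteq\Omega_{t'}$.
Since the Jacobian of $F_\tau$ is the constant ${\rm e}^{h\tau}$,
the map $u\mapsto u'={\rm e}^{-h\tau/2}u\circ F_{-\tau}$ from $H^1_0(\Omega_t)$ to $H^1_0(\Omega_{t'})$
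preserves $L^2$-norms, and
\begin{align*}
 \|\nabla u'\|^2=\|F_{-\tau}\nabla u\|^2\le\|\nabla u\|^2-\bigl(1-{\rm e}^{-2\tau}\bigr)\|\partial_1u\|^2.
\end{align*}
Strict convexity of $b$ in this one direction suffices, because $\|\partial_1u\|\ge cL^{-1}\|u\|$ on the box.
By the min-max principle, $k_j(t')^2\le k_j(t)^2-cL^{-2}\tau$.
This gives the inequality. It also shows that $k_j(t)\le1$ implies $k_j(0)\le1$, that is, $j\le N_L(0)$.
\end{proof}

\begin{Theorem}\label{wegner}
For any Borel set $J\subseteq\R$, we have $\PP(\sigma_L(x)\cap J\ne\varnothing)\le CL^{3m}|J|^{1/24}$.
\end{Theorem}

\begin{proof}
We may assume that $x=0$, $J\subseteq[1/L,1]$, and $|J|>0$.
The size parameter of $\xi_t$ is uniformly distributed on $[t,1+t]$.
Given this parameter, the centers of $\xi_t$ form a Poisson process in the corresponding box.
Its intensity is the constant $\rho{\rm e}^{-ht}$, since $\diver X=h$.
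In case (M), the radii have density ${\rm e}^{-t}g({\rm e}^{-t}r)$.
This density is within $C|t|$ of $g$ in $L^1$, since $g$ has bounded variation.
Two Poisson processes can be coupled so that the probability that they differ
is at most the total variation of the difference of their intensity measures.
Hence the laws of $\xi$ and $\xi_t$ differ by at most $CL^m|t|$ on each event.

Let $0<\tau\le1$.
By Lemma~\ref{speed}, the set of $t\in[-\tau,0]$ for which $T(\xi_t)$ has spectrum in $J$
has measure at most $CL^2|J|N_L(0)$.
Averaging over $t\in[-\tau,0]$ and using $\min(1,a)\le a^{1/12}$ and Proposition~\ref{count}, we obtain
\begin{align*}
 \PP(\sigma_L(0)\cap J\ne\varnothing)
 &\le CL^m\tau+\EE\min\bigl(1,CL^2|J|N_L(0)/\tau\bigr)\\
 &\le CL^m\tau+CL^{2m+1/6}(|J|/\tau)^{1/12}.
\end{align*}
Now choose $\tau=|J|^{1/2}$.
\end{proof}

\begin{Corollary}\label{twobox}
If $L',L''\le L$ and $|x-y|_\infty\ge12L$, then, for all $\eta>0$,
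\begin{align*}
 \PP\bigl(\dist(\sigma_{L'}(x),\sigma_{L''}(y))\le2\eta\bigr)\le CL^{3m}\eta^{1/288}.
\end{align*}
\end{Corollary}

\begin{proof}
The two operators are independent.
Conditioning on the second, we bound the probability by $\EE\min\bigl(1,CL^{3m}\eta^{1/24}N_{L''}(y)\bigr)$.
Proposition~\ref{count} applies as before.
\end{proof}

\section{Decay of solutions}

We follow the scheme of von Dreifus and Klein~\cite{DK89};
for the descent through concentric shells, compare Chulaevsky~\cite{Ch14}.
Let $L_0$ be any sufficiently large integer, and set
\begin{align*}
 \kappa=L_0^{-1/4},\qquad I=[\kappa,2\kappa],\qquad Y_n=2^{n+10},\qquad L_{n+1}=Y_nL_n,\qquad
 \eta_n=\exp\bigl(-L_n^{1/2}\bigr).
\end{align*}
From now on, $x$ and $y$ denote lattice points.
We define sets $\Sigma_n(x)\subseteq I$ of exceptional frequencies.
Let $\Sigma_0(x)=\varnothing$ on $G_{L_0}(x)$ and $\Sigma_0(x)=I$ otherwise.
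Let $\Sigma_{n+1}(x)$ consist of all $k\in I$ such that
\begin{enumerate}\itemsep=0pt
\item[(a)] $\dist(k,\sigma_{jL_n}(x))\le\eta_n$ for some $1\le j\le Y_n$, or
\item[(b)] $k\in\Sigma_n(y_1)\cap\dots\cap\Sigma_n(y_4)$ for some $y_1,\dots,y_4$ with $|y_i-x|_\infty\le L_{n+1}$
and $|y_i-y_j|_\infty\ge12L_n$ for $i\ne j$.
\end{enumerate}
By induction, $\Sigma_n(x)$ is a finite union of closed intervals
and depends only on the obstacles with centers in $Q_{6L_n}(x)$ and the $s_{L,y}$ with $y\in Q_{6L_n}(x)$.
Let $p_n$ be the supremum of $\PP(\Sigma_n(x)\cap\Sigma_n(y)\ne\varnothing)$ over all $x$, $y$ with $|x-y|_\infty\ge12L_n$.

\begin{Lemma}\label{prob}
As $n\to\infty$, $p_n$ tends to zero faster than any power of $1/L_{n+1}$.
\end{Lemma}

\begin{proof}
If $k\in\Sigma_{n+1}(x)\cap\Sigma_{n+1}(y)$, then (b) holds at one of the two points or (a) holds at both.
In (b), the events that $\Sigma_n(y_1)$ meets $\Sigma_n(y_2)$ and that $\Sigma_n(y_3)$ meets $\Sigma_n(y_4)$ are independent.
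Together with Corollary~\ref{twobox}, this gives
\begin{align*}
 p_{n+1}\le2(3L_{n+1})^{4m}p_n^2+CY_n^2L_{n+1}^{3m}\eta_n^{1/288}.
\end{align*}
Put $\theta_n=(3/2)^n(\log L_0)^2$, and note that $\log L_{n+1}\le\log L_0+C(n+1)^2$.
As $L_0\to\infty$, both $(\log L_{n+1})/\theta_n$ and $\theta_n/L_n^{1/2}$ tend to zero, uniformly in $n$.
Hence $p_n\le{\rm e}^{-\theta_n}$ implies $p_{n+1}\le{\rm e}^{-\theta_{n+1}}$.
By Proposition~\ref{poinc}, $p_0\le{\rm e}^{-\theta_0}$.
The claim follows, since $\theta_n/\log L_{n+1}\to\infty$ as $n\to\infty$.
\end{proof}

\begin{Lemma}\label{decay}
There are deterministic constants $M_n>0$ and $\mu_n\ge\mu=\kappa/56$ such that,
for all $k\in I\setminus\Sigma_n(x)$ and $\Psi\in\dom T$,
\begin{align}\label{good}
 \|1_x\Psi\|\le{\rm e}^{-\mu_nL_n}\max_{|y-x|_\infty\le L_n}\|1_y\Psi\|+M_n\|(T-k)\Psi\|_{Q_{L_n}(x)}.
\end{align}
\end{Lemma}

\begin{proof}
Let $n=0$ and $Q=Q_{L_0}(x)$, so that $G_{L_0}(x)$ holds.
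Suppose that $\Phi=(u,v)\in\dom T$ vanishes outside $Q$, and put $\ve=\|(T-k)\Phi\|/k$.
Then $\dd^*v-ku$ and $\dd u-kv$ have norm at most $k\ve$.
Since $\dd^*v\perp\ker\dd$, the component of $u$ in $\ker\dd$ has norm at most $\ve$.
Since $L_0^{1/5}\le1/(2k)$, Proposition~\ref{poinc} yields $\|u\|\le\ve+(\|v\|+\ve)/2$.
On the other hand, $\langle\dd u,v\rangle=\langle u,\dd^*v\rangle$ implies $\|v\|^2-\|u\|^2\le\ve(\|u\|+\|v\|)$,
that is, $\|v\|\le\|u\|+\ve$.
Thus $\|u\|\le4\ve$ and $\|v\|\le5\ve$, and therefore
\begin{align*}
 \kappa\|\Phi\|\le7\|(T-k)\Phi\|.
\end{align*}
Apply this to $\Phi=\chi\Psi$, where $\chi=\bigl({\rm e}^{-\gamma|\,\cdot\,-x|_\infty}-{\rm e}^{-\gamma L_0}\bigr)_+$
and $\gamma=\kappa/14$.
We have $|\nabla\chi|\le\gamma(\chi+{\rm e}^{-\gamma L_0})1_Q$. Hence~\eqref{comm} gives
\begin{align*}
 \|\chi\Psi\|\le{\rm e}^{-\gamma L_0}\|\Psi\|_Q+14\kappa^{-1}\|(T-k)\Psi\|_Q.
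\end{align*}
Since $\chi\ge1/2$ on $Q_1(x)$ and $\gamma L_0=L_0^{3/4}/14$, we obtain~\eqref{good} with $\mu_0=\kappa/28$.

For the inductive step, write $l=L_n$, $Y=Y_n$, $L=Yl$, and let $k\in I\setminus\Sigma_{n+1}(x)$.
Set
\begin{align*}
 S_j=\{y\mid(j-1)l<|y-x|_\infty\le jl\},\qquad a_j=\max_{|y-x|_\infty\le jl}\|1_y\Psi\|,\qquad e=\|(T-k)\Psi\|_{Q_L(x)}.
\end{align*}
Since (a) fails and $[k-\eta_n,k+\eta_n]\subseteq[1/L_0,1]$,
the distance of $k$ to the whole spectrum of $T_{jl}(x)$ is at least $\eta_n$, for $1\le j\le Y$.
Multiply $\Psi$ by a $1$-Lipschitz cutoff function which equals $1$ on $Q_{jl-1}(x)$ and vanishes outside $Q_{jl}(x)$.
By~\eqref{comm} and~\eqref{local},
\begin{align*}
 a_{j-1}\le\eta_n^{-1}\Bigl(e+(3L)^m\max_{y\in S_j}\|1_y\Psi\|\Bigr).
\end{align*}
The right-hand side then also bounds $a_j$.

Since (b) fails, the $y$ with $|y-x|_\infty\le L$ and $k\in\Sigma_n(y)$ lie in at most three cubes $Q_{12l}(y_i)$.
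These meet at most $75$ of the shells $S_j$.
For the other $j\in\{1,\dots,Y-1\}$, the inductive hypothesis applies at all points of $S_j$.
Since $(3L)^m\le\eta_n^{-1}$, it gives
\begin{align*}
 a_j\le{\rm e}^{-\mu'l}a_{j+1}+M'e,\qquad\mu'=\mu_n-2l^{-1/2}>0,
\end{align*}
with a deterministic $M'$.
For the remaining $j$, we use $a_j\le a_{j+1}$.
Hence $\|1_x\Psi\|\le{\rm e}^{-\mu'l(Y-76)}a_Y+YM'e$, which is~\eqref{good} with
\begin{align*}
 \mu_{n+1}=(1-76/Y_n)\bigl(\mu_n-2L_n^{-1/2}\bigr).
\end{align*}
Finally, $\sum76/Y_n<1/4$ and $\sum2L_n^{-1/2}\le4\kappa^2\le\mu_0/4$, so that $\mu_{n+1}\ge\mu_0/2=\mu$.
\end{proof}

\section{Pure point spectrum}

We keep the notation of the previous section and write $P=P_I$.
The kernel of $T$ may be of infinite dimension even locally.
Nevertheless, the local traces $\tau_L(x)=\|1_{Q_L(x)}P\|_{\HS}^2$ are under control.

\begin{Lemma}\label{trace}
For $L\ge L_0$, we have $\EE\,\tau_L(x)^{1/12}\le CL^{2m}$.
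\end{Lemma}

\begin{proof}
Let $x=0$ and $k=3\kappa/2$, so that $\|(T-k)P\|\le\kappa/2$.
For $j\ge2$, choose $0\le\chi_j\le1$, equal to $1$ on $Q_{(j-1)L_0}$ and to $0$ outside $Q_{jL_0}$,
with $|\nabla\chi_j|\le1/L_0\le\kappa/4$.
Let $\Pi_j$ be the spectral projection of $T_{jL_0}(0)$ associated to $[k-\kappa,k+\kappa]$.
Its rank is at most $N_{jL_0}(0)$, and $R_j=(T_{jL_0}(0)-k)^{-1}(1-\Pi_j)$ has norm at most $1/\kappa$.
View all these operators as acting on fields over $\R^m$, by restriction and extension by zero.
By~\eqref{local}, $Z_j=\chi_jP$ satisfies
\begin{align*}
 Z_j=\Pi_jZ_j+\mathcal L_j(Z_{j+1}),\qquad\text{where}\quad
 \mathcal L_j(Z)=R_j\bigl(\chi_jZ(T-k)P+[T,\chi_j]Z\bigr).
\end{align*}
The linear map $\mathcal L_j$ has norm at most $3/4$, both for the operator norm and for the Hilbert--Schmidt norm.
Iteration therefore expresses $Z_j$ as a norm convergent series and shows that
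\begin{align*}
 \|Z_j\|_{\HS}\le\sum_{i\ge0}(3/4)^iN_{(j+i)L_0}(0)^{1/2}.
\end{align*}
Take the power $1/6$, which is subadditive, and apply Proposition~\ref{count}.
\end{proof}

The passage from two-box estimates to dynamical bounds is familiar for Schr\"odinger operators; see~\cite{GK01}.
The inhomogeneous term in~\eqref{good} allows us to do without generalized eigenfunctions.

\begin{proof}[Proof of Theorem~\ref{thmM}]
The spectrum as a set was determined in Observation~\ref{spec}.
Let $W(x,y)$ be the supremum of $\|1_xf(T)P1_y\|$ over all Borel functions $f$ with $|f|\le1$.
It is measurable, since a countable family of continuous functions gives the same supremum.

Suppose that $\Sigma_n(x)\cap\Sigma_n(y)=\varnothing$.
Divide $I$ into finitely many disjoint intervals $J$ of length at most ${\rm e}^{-\mu L_n}/M_n$,
and choose a point $k$ in each of them.
Then $k\notin\Sigma_n(z)$ for $z=x$ or $z=y$.
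Square~\eqref{good} at $z$, and sum over an orthonormal basis of the range of $P_J$.
Since $\|1_Q(T-k)P_J\|_{\HS}\le|J|\,\|1_QP_J\|_{\HS}$ for any cube $Q$, we get
\begin{align*}
 \|1_zP_J\|_{\HS}\le2{\rm e}^{-\mu L_n}\|1_{Q_{2L_n}(z)}P_J\|_{\HS}.
\end{align*}
For any $Q$, the numbers $\|1_QP_J\|^2_{\HS}$ add up to $\|1_QP\|^2_{\HS}$. Therefore
\begin{align*}
 W(x,y)\le\sum\nolimits_J\|1_xP_J\|_{\HS}\|1_yP_J\|_{\HS}\le{\rm e}^{-\mu L_n}\bigl(\tau_{2L_n}(x)+\tau_{2L_n}(y)\bigr).
\end{align*}
We always have $W\le1$. By Lemma~\ref{trace}, we conclude that
\begin{align}\label{dyn}
 \EE\,W(x,y)\le p_n+CL_n^{2m}{\rm e}^{-\mu L_n/12}\qquad\text{if}\quad12L_n\le|x-y|_\infty<12L_{n+1}.
\end{align}
By Lemma~\ref{prob}, this decays faster than any power of $|x-y|$.
This proves (3), for $I$ and all its subintervals.

In particular, $\sum_xW(x,y)<\infty$ for all $y$, almost surely.
Hence, for any $\Phi$, the orbit ${\rm e}^{-{\rm i}tT}P1_y\Phi$ is uniformly small outside large cubes.
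Since the operators $1_{Q_L}P$ are compact, the orbit is precompact.
Thus $P1_y\Phi$ lies in the closed span of the eigenvectors of $T$.
Such vectors span a dense subspace of the range of $P$, which proves (1).

By Lemma~\ref{prob} and the Borel--Cantelli lemma, almost surely, for each $x$ and all large $n$,
\begin{align}\label{annulus}
 \Sigma_n(x)\cap\Sigma_n(y)=\varnothing\qquad\text{whenever}\quad12L_n\le|y-x|_\infty\le36L_{n+1}.
\end{align}
Let $T\Psi=k\Psi$ with $k\in I$ and $\|\Psi\|=1$, and choose $x$ with $1_x\Psi\ne0$.
By~\eqref{good}, $k\in\Sigma_n(x)$ for all large $n$.
Hence~\eqref{good} applies at all points of the annulus in~\eqref{annulus}.
If $24L_n\le|y-x|_\infty<24L_{n+1}$, we can iterate it $\lfloor|y-x|_\infty/(2L_n)\rfloor$ times, starting at $y$,
without leaving the annulus.
This gives $\|1_y\Psi\|\le{\rm e}^{-\mu|y-x|_\infty/3}$ for all $y$ far from $x$, which proves (2).

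The intervals $I=\bigl[L_0^{-1/4},2L_0^{-1/4}\bigr]$, with $L_0$ sufficiently large, cover an interval $(0,k_*]$.
Any compact subinterval of it is covered by finitely many of them, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmS}]
The preceding proof applies word for word to the operator $T$ of case (S).
Now $\Delta=\dd^*\dd$ is the first diagonal block of $T^2$, and $(u,v)\mapsto(u,-v)$ conjugates $T$ to $-T$.
Hence, if $f$ is a bounded Borel function which vanishes outside $[\kappa^2,4\kappa^2]$,
then $f(\Delta)$ is the first diagonal block of $2f(T^2)P$.
Thus (3) for $\Delta$ follows from~\eqref{dyn}.
The positive parts of $T$ and $\Delta^{1/2}$ are unitarily equivalent,
which gives (1) and $\sigma(\Delta)=[0,\infty)$.
Finally, if $\Delta u=k^2u$ with $k>0$, then $(u,\nabla u/k)$ is an eigenvector of $T$ with eigenvalue $k$,
which gives (2).
\end{proof}

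\appendix

\section{Some percolation theory}\label{secperc}

For balls of equal radii, Lemma~\ref{perc} is contained in the work of Penrose and Pisztora.
We deduce the case of random radii from it.
Join two centers by an edge if their Euclidean distance is at most $2$.
Since the radii are at least $1$, the corresponding balls then meet.
We use the following form of the uniqueness of the crossing component~\cite{PP96}; see also~\cite[Chapter~10]{Pe03}.

\begin{Theorem}\label{pp}
Let $\rho>\rho_c$ and $\ell$ be large.
With probability at least $1-\exp(-c\ell^{1/6})$, the graph of the centers in $Q_\ell$
has exactly one component of diameter greater than $\ell^{1/6}$, and the diameter of this component exceeds $\ell$.
\end{Theorem}

\begin{proof}[Proof of Lemma~\ref{perc}]
Let $w=\lceil\ell^{1/5}\rceil$.
Call a set of centers a \emph{string} if it is connected in the above graph and has diameter in $(w,2w]$.
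By Theorem~\ref{pp}, $Q_w$ contains a string with probability at least $1/2$.
The point of the string with the smallest first coordinate lies in one of $8w^3$ unit cells.
By the invariance of $\omega$ under motions, we obtain the following statement.
\begin{enumerate}
\item[$(*)$] Let $q'$ be an axis-parallel unit cube and $H\supseteq q'$ a half-space bounded by the plane of a face of $q'$.
With probability at least $cw^{-3}$, there is a string in $H$ which meets $q'$.
\end{enumerate}

Fix a unit cell $q$ which meets $Q_{5\ell}$, with midpoint $z$.
Any two balls with centers in $q$ meet.
For $1\le j\le j_*=\lfloor\ell/(4w)\rfloor$, let $U_j=Q_{3jw}(z)$.
Let $\mathcal F_j$ be the $\sigma$-algebra generated by the balls with centers in $U_j$,
and let $\mathcal C_j$ be the family of balls which are joined to a ball centered in $q$ by a chain with centers in $U_j$.
Let $A_j$ be the event that a ball with center outside $U_j$ meets a ball of $\mathcal C_j$,
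and $A_j'$ the event that the centers of $\mathcal C_{j+1}$ contain a string.
Both belong to $\mathcal F_{j+1}$. We claim that, for $j<j_*$,
\begin{align}\label{attach}
 \PP(A_j\cap A_j'\mid\mathcal F_j)\ge cw^{-3}\,\PP(A_j\mid\mathcal F_j).
\end{align}

Any ball which realizes $A_j$ has its center in the collar $U_j'\setminus U_j$, where $U_j'=Q_{3jw+2r_0}(z)$.
Color the balls with centers in the collar red or blue by independent fair coins.
The red balls, the blue balls, the balls centered outside $U_j'$, and $\mathcal F_j$ are independent.
With conditional probability at least $\PP(A_j\mid\mathcal F_j)/2$, a red ball realizes $A_j$.
Given $\mathcal F_j$ and the red balls, select such a ball, and let $y$ be its center.
Then $y$ lies beyond some face of $U_j$.
Let $y'$ be its projection to the corresponding face of $U_j'$,
and $q'$ the unit cube outside $U_j'$ which has a face with midpoint $y'$.
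The segment from $y$ to $y'$ runs in the collar and has length at most $2r_0$.
Hence, with probability at least $c$, a path of blue centers in the graph leads from $y$ to within distance $1/2$ of $y'$.
The end of such a path is adjacent to every center in $q'$.
Independently, by $(*)$, with probability at least $cw^{-3}$ a string outside $U_j'$ meets $q'$.
Since $2r_0+1+2w<3w$, this string lies in $U_{j+1}$. This proves~\eqref{attach}.

By~\eqref{attach}, $\PP(A_j\setminus A_j'\mid\mathcal F_j)\le1-cw^{-3}$.
Hence the probability that $A_j\setminus A_j'$ occurs for all $j<j_*$ is at most $\exp(-c\ell^{1/5})$.
If $q$ contains the center of a grounded ball, then all $A_j$ occur.
Summing over $q$, we see that, outside an event of probability $C\ell^3\exp(-c\ell^{1/5})$,
each grounded ball with center in $Q_{5\ell}$ is joined to a string in $Q_{6\ell}$ by a chain with centers in $Q_{6\ell}$.

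Since $w\ge(6\ell)^{1/6}$, Theorem~\ref{pp} for $Q_{6\ell}$ shows that all these strings lie in one component
of the graph in $Q_{6\ell}$.
Theorem~\ref{pp} for $Q_{2\ell}$ provides a grounded ball with center in $Q_{2\ell}$.
The exceptional probabilities add up to less than $\exp(-\ell^{1/7})$.
\end{proof}

\end{document}
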